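\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,pifont,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{{\rm i}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\tp}{\mathtt{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remarks}{Remarks}[section]
\numberwithin{equation}{section}

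\title{Almost global existence for active scalar equations on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove almost global existence for smooth periodic perturbations of a uniform gradient in the generalized surface quasi-geostrophic equation $(\textnormal{gSQG})_\alpha$ on $\T^2$. The direction of the gradient is Diophantine and $\alpha\in(0,2)$ lies outside a set of Hausdorff dimension zero. For any $N$, every datum of size $\eps$ in a high enough Sobolev space gives a solution which stays of size $\eps$ up to the time $\eps^{-N}$. For Gevrey data the time is $\exp(c|\log\eps|^{9/8})$. The same holds for the Charney-Hasegawa-Mima equation, for almost every deformation radius. As in the KAM theory of Hassainia, Hmidi and Masmoudi for patches, we use the order $\alpha$ to avoid resonances. The proof combines this idea with a contour dynamics formulation for all the level lines at once and with an Egorov type theorem for polynomial functionals.
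\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work deals with the long time behavior of smooth solutions to the generalized surface quasi-geostrophic equation near a profile with constant gradient. Given a unit vector $b\in\RR^2$, we consider a scalar $\Theta=b\cdot x+\theta(t,x)$, where $\theta$ is periodic with zero average, which is transported by the velocity generated by $\theta$. This gives
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\partial_t\theta+u\cdot\nabla\theta+u\cdot b=0,\qquad (t,x)\in\RR\times\T^2,&\\
u=-\nabla^\perp\psi,\qquad \psi=(\lambda^2-\Delta)^{-1+\frac\alpha2}\theta,&\\
\theta_{|t=0}=\theta_0,&
\end{array}\right.
\end{equation}
with $\T^2=\RR^2/2\pi\Z^2$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\alpha\in[0,2)$ and $\lambda\geqslant0$.

Our main case is $\lambda=0$, which is the dispersive $(\textnormal{gSQG})_\alpha$ equation. It reduces to the Euler equation on the $\beta$-plane for $\alpha=0$, and to the SQG equation \cite{CMT} with a mean temperature gradient for $\alpha=1$. For $\alpha=0$ and $\lambda>0$ one obtains the Charney-Hasegawa-Mima equation for Rossby waves and plasma drift waves \cite{HM}, with deformation radius $1/\lambda$.

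Smooth solutions exist locally in time in the whole range of $\alpha$, see \cite{CCCGW}. Data of size $\eps$ remain of that size for a time of order $\eps^{-1}$. For $\alpha>0$ no global regularity theory is available, and for $\alpha=0$ the known global bounds on high Sobolev norms are double exponential. We ask whether small solutions exist and stay small for times $\eps^{-N}$ with $N$ arbitrary. This property is usually called almost global existence.

\subsection{Long time regularity for active scalars}
On the plane, the term $u\cdot b$ makes localized waves decay. Elgindi and Widmayer \cite{EW} used this to reach the time $\eps^{-4/3}$ for the dispersive SQG equation, later improved to $\eps^{-4}$ by Jurja and Widmayer \cite{JW}. Pusateri and Widmayer \cite{PW} proved global stability for the $\beta$-plane equation.

On the torus there is no decay. Feola, Franzoi and Montalto \cite{FFM} studied the long time dynamics of forced rotating fluids near large traveling waves. For general small data of \eqref{eq} on $\T^2$, we know of no earlier result which improves the time $\eps^{-1}$ by a power of $\eps$.

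More is known for patches, where the problem becomes one-dimensional. Hassainia, Hmidi and Masmoudi \cite{HHM} constructed quasi-periodic patches near the disc for most $\alpha\in(0,\frac12)$. Their key idea is that the order of the operator can play the role of the external parameter of KAM theory. The range $\alpha\in(1,2)$ was treated by G\'omez-Serrano, Ionescu and Park \cite{GIP}. Stability of the disc up to the time $\eps^{-2}$ was proved in \cite{BCGS} for $\alpha\in(1,2)$ and in \cite{MMS} for $\alpha\in(0,1)$.

\subsection{Almost global solutions of Hamiltonian equations}
For semilinear equations, almost global existence follows from the Birkhoff normal form theory of Bambusi \cite{Bam}, Delort-Szeftel \cite{DS} and Bambusi-Gr\'ebert \cite{BG}. We refer to \cite{BFM} for flat tori of any dimension, and to Faou and Gr\'ebert \cite{FG} for times of the form $\exp(|\log\eps|^{1+\delta})$ with analytic data.

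In quasi-linear equations the normal form transformations lose derivatives. Delort overcame this for Klein-Gordon equations on the circle and on spheres \cite{Del1,Del2}. Gravity-capillary waves on the circle were treated in \cite{BD,BMM}. The quasi-linear results known to us on $\T^2$ reach a fixed power of $\eps$. For Schr\"odinger equations the time is $\eps^{-4}$ \cite{FGI}. For gravity-capillary waves, Ionescu and Pusateri \cite{IP} obtained $\eps^{-5/3+}$, and Feola, Montalto and Murgante \cite{FMM} recently obtained $\eps^{-2}$. When the dispersion is sublinear, as in \eqref{eq}, a resonant transport term can in fact make the Sobolev norms of small solutions grow. This was shown for water waves with constant vorticity in \cite{LMMT}.

\subsection{Main results and ideas of the proof}
All the functions on $\T^2$ are real, and the unknowns have zero average. Integrals are taken for the normalized measure. We write
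$$
\theta=\sum_{j\in\Z^2_*}\theta_je^{\ii j\cdot x},\qquad \|\theta\|_s^2\triangleq\sum_{j\in\Z^2_*}|j|^{2s}|\theta_j|^2,\qquad \Z^2_*\triangleq\Z^2\setminus\{0\}.
$$
The level lines of $b\cdot x$ have direction $\nu\triangleq(b_2,-b_1)$. We say that $b$ is \emph{Diophantine} if there are $c_0,\tau_0>0$ such that
\begin{equation}\label{dioph}
\forall j\in\Z^2_*,\qquad |\nu\cdot j|\geqslant c_0|j|^{-\tau_0}.
\end{equation}
This holds for almost every $b$, and for every $b$ whose slope is an irrational algebraic number.

\begin{theorem}\label{thm1}
Let $b$ be Diophantine and $\lambda\geqslant0$. There is a set $\mathcal N\subset(0,2)$ of Hausdorff dimension zero such that the following holds for every $\alpha\in(0,2)\setminus\mathcal N$, with a constant $C=C(b,\alpha,\lambda)$.

For each integer $N\geqslant1$ there is $\sigma_N\in[N,CN^5]$, and for each $s\geqslant0$ there is $\eps_{N,s}>0$, such that if $\theta_0\in C^\infty(\T^2)$ and
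$$
\eps\triangleq\|\theta_0\|_{\sigma_N}\leqslant\eps_{N,s},
$$
then \eqref{eq} has a unique smooth solution on $[-\eps^{-N},\eps^{-N}]$, and on this interval
\begin{equation}\label{bound}
\tfrac12\|\theta_0\|_s\leqslant\|\theta(t)\|_s\leqslant2\|\theta_0\|_s.
\end{equation}
For $s\leqslant\sigma_N$ one can take $\eps_{N,s}=\exp(-CN^8)$.

The same conclusion holds for every fixed $\alpha\in[0,2)$, provided that $\lambda>0$ lies outside a set of Hausdorff dimension zero.
\end{theorem}

The explicit constants give a quantitative bound for analytic and Gevrey data.

\begin{theorem}\label{thm2}
Let $(b,\alpha,\lambda)$ be as in Theorem $\ref{thm1}$, and let $\rho>0$, $g\in(0,1]$ and $s\geqslant0$. There are $c,\eps_0>0$ such that if $0<\eps\leqslant\eps_0$ and
$$
\sum_{j\in\Z^2_*}e^{2\rho|j|^g}|\theta_{0,j}|^2\leqslant\eps^2,
$$
then the solution of \eqref{eq} is smooth and satisfies \eqref{bound} for $|t|\leqslant\exp\big(c|\log\eps|^{9/8}\big)$.
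\end{theorem}

When $\lambda=0$, the two classical exponents $\alpha=0$ and $\alpha=1$ have exact resonances, and Theorem \ref{thm1} does not apply to them. For these we prove the following weaker statement.

\begin{theorem}\label{thm3}
Let $\lambda=0$ and consider one of the two cases:
\begin{enumerate}
\item $\alpha=0$, $b$ is Diophantine, and $q=3$;
\item $\alpha=1$, $b$ lies outside a null subset of the unit circle, and $q=2$.
\end{enumerate}
There is $\sigma>0$, and for each $s\geqslant0$ there is $c>0$, such that if $\theta_0$ is smooth and $\eps\triangleq\|\theta_0\|_\sigma\leqslant c$, then the solution is smooth and satisfies \eqref{bound} for $|t|\leqslant c\,\eps^{-q}$.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item No small datum is excluded, no symmetry is imposed, and the singular range $\alpha\in(1,2)$ is covered. As far as we know, this is the first almost global existence theorem for all small data of an inviscid active scalar equation on $\T^2$.
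\item By scaling, Theorem $\ref{thm1}$ also concerns large data. Fix any smooth $\theta_0$ and replace $b$ by $Bb$ in \eqref{eq}. As $B\to\infty$, the solution exists and satisfies \eqref{bound} for a time which grows faster than any power of $B$.
\item If $b$ has rational slope, there are stationary periodic shear flows along the level lines, and infinitely many linear frequencies vanish. We make no claim in that case. We have not tried to optimize the exponents $5$, $8$ and $9/8$.
\end{enumerate}
\end{remarks}

The proof consists in finding, for every $N$, a polynomial $\cE(\theta)$ comparable to $\|\theta\|_s^2$ and such that
$$
\Big|\frac{d}{dt}\cE(\theta)\Big|\leqslant C\|\theta\|_\sigma^{N-1}\|\theta\|_s^2,
$$
with $\sigma$ independent of $s$. There are four steps.

\smallskip
\ding{202} \emph{Contour dynamics.} The scalar $\Theta$ has no critical point, so its level lines are graphs. Their displacement $\eta$ solves $\partial_t\eta=\partial_\nu\nabla H(\eta)$. This is the Hamiltonian form used in \cite{HHM} for the boundary of a patch, now written for a foliation of the torus. Coordinates of this kind go back to Virasoro \cite{Vir} and to Zakharov and Piterbarg \cite{ZP}. We use that the map $\eta\mapsto\theta$ is the time one flow of the inviscid Burgers equation, and we use it only at the level of formal series.

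\smallskip
\ding{203} \emph{The order as a parameter.} The linear frequencies are $\Omega_j=(\nu\cdot j)(\lambda^2+|j|^2)^{\frac\alpha2-1}$. Following \cite{HHM}, we move $\alpha$ and prove a transversality property in the sense of R\"ussmann \cite{Russ}, here by a Vandermonde argument as in \cite{Bam}. The only resonances that survive are those in which the wave vectors on each circle $|j|={\rm const}$ add up to zero. They preserve every Sobolev norm. They also carry no momentum, so they cannot create the non-constant transport term of \cite{LMMT}.

\smallskip
\ding{204} \emph{An Egorov type theorem.} In \cite{HHM}, conjugation by the flow of $\partial_\theta\mathcal T$, with $\mathcal T$ self-adjoint, is shown to preserve the order of a pseudo-differential operator. We prove a counterpart for polynomial functionals. The class we use consists of polynomials whose coefficients are holomorphic symbols in the two largest frequencies, with a loss in the remaining ones. Such classes originate in \cite{DS,Del1}. Ours is stable under the Poisson bracket and under the Burgers flow.

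\smallskip
\ding{205} \emph{Normal form of the energy.} Since $\Omega_j$ grows sublinearly, a small divisor with two very large frequencies is governed by the small ones. This is familiar on the circle \cite{HHM,BFP,MMS}, and it makes no use of the dimension. The homological equation can therefore be solved within our class. We apply the resulting Lie series to the Sobolev norm and truncate, in the spirit of the modified energies of \cite{Del1,HITW}. As \eqref{eq} is quadratic in $\theta$, the error is a single homogeneous polynomial of the same class.

\section{Hamiltonian reformulation}

Set $\mm(j)\triangleq(\lambda^2+|j|^2)^{\frac\alpha2-1}$, so that $\psi=\mm(D)\theta$, and write $\partial_v=v\cdot\nabla$. The basis $(\nu,b)$ is orthonormal and positively oriented, so $u=(\partial_b\psi)\nu-(\partial_\nu\psi)b$. Hence \eqref{eq} reads
\begin{equation}\label{X}
\partial_t\theta=X(\theta)=X_0(\theta)+X_1(\theta),\qquad X_0(\theta)\triangleq\partial_\nu\psi,\qquad X_1(\theta)\triangleq\partial_\nu\psi\,\partial_b\theta-\partial_b\psi\,\partial_\nu\theta.
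\end{equation}
The energy is $H_2(\theta)\triangleq\frac12\int\theta\,\mm(D)\theta$. Gradients are taken in $L^2$ and are defined modulo constants.

\subsection{Contour dynamics of the level lines}
Let $\eta$ be smooth with zero average and $\|\partial_b\eta\|_{L^\infty}<1$. The map $z\mapsto x(z)\triangleq z-\eta(z)b$ is a diffeomorphism of $\T^2$ with Jacobian $1-\partial_b\eta$. We define $\theta=\Phi(\eta)$ by
\begin{equation}\label{Phi}
\theta\big(z-\eta(z)b\big)=\eta(z).
\end{equation}
Then $\Theta(x(z))=b\cdot z$. In other words, the level lines of $\Theta$ are the images of the straight lines $b\cdot z={\rm const}$.

\begin{lemma}\label{lem-contour}
Let $\theta=\Phi(\eta)$ and $H\triangleq H_2\circ\Phi$.
\begin{enumerate}
\item The function $\theta$ has zero average, and $\nabla H(\eta)(z)=\psi(x(z))$.
\item One has $d\Phi(\eta)\big[\partial_\nu\nabla H(\eta)\big]=X(\theta)$.
\item The function $V(r)\triangleq r^{-1}\Phi(r\eta)$ is smooth for $|r|\leqslant1$ and solves $\partial_rV=V\partial_bV$, $V(0)=\eta$.
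\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{Phi} with respect to $z$ and to $\eta$ gives, at $x=x(z)$,
\begin{equation}\label{dPhi}
\partial_v\theta(x)=\big(1+\partial_b\theta(x)\big)\partial_v\eta(z),\qquad d\Phi(\eta)[h](x)=\big(1+\partial_b\theta(x)\big)h(z).
\end{equation}
The choice $v=b$ shows that $(1+\partial_b\theta(x))(1-\partial_b\eta(z))=1$.

\smallskip
\textbf{(i)} Changing variables, we get $\int\theta=\int\eta(1-\partial_b\eta)=0$ and
$$
dH(\eta)[h]=\int\psi\;d\Phi(\eta)[h]\,dx=\int\psi(x(z))h(z)\,dz.
$$

\textbf{(ii)} By (i), $\partial_\nu\nabla H(\eta)(z)=\partial_\nu\psi(x)-\partial_b\psi(x)\partial_\nu\eta(z)$. Using both identities in \eqref{dPhi},
$$
d\Phi(\eta)\big[\partial_\nu\nabla H(\eta)\big]=(1+\partial_b\theta)\partial_\nu\psi-\partial_b\psi\,\partial_\nu\theta=X(\theta).
$$

\textbf{(iii)} The function $V$ is defined by $V(r,z-r\eta(z)b)=\eta(z)$. It suffices to differentiate this relation in $r$.
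\end{proof}

\subsection{Polynomials and formal conjugation}
For a tuple $\bj=(j_1,\dots,j_n)\in(\Z^2_*)^n$ we set
$$
\tp(\bj)\triangleq j_1+\dots+j_n,\qquad \langle\bj\rangle\triangleq1+|j_1|+\dots+|j_n|.
$$
The empty tuple has $\tp=0$ and $\langle\,\cdot\,\rangle=1$. The size $\langle\bj\rangle$ does not increase when entries are deleted or replaced by their sum.

A \emph{polynomial of degree} $n\geqslant2$ is a functional
$$
F(\eta)=\frac1{n!}\sum_{\tp(\bj)=0}F(\bj)\,\eta_{j_1}\cdots\eta_{j_n},
$$
whose coefficient $F(\bj)$ is symmetric, has polynomial growth, and satisfies $F(-\bj)=\overline{F(\bj)}$. It is a continuous real form on $C^\infty(\T^2)$. A \emph{formal series} is a formal sum of polynomials, one for each degree.

For a unit vector $v$, define
$$
\{F,G\}_v\triangleq\int\nabla F\;\partial_v\nabla G=dF\big[\partial_v\nabla G\big].
$$
Since $\partial_v$ is a constant skew-symmetric operator, this bracket is antisymmetric and satisfies the Jacobi identity. If $F$ and $G$ have degrees $n$ and $n'$, then $\{F,G\}_v$ has degree $r=n+n'-2$ and coefficient
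\begin{equation}\label{bracket}
\{F,G\}_v(\bj)=\sum_{\substack{S\subset\{1,\dots,r\},\ \#S=n'-1\\ p_S\neq0}}\ii\,(v\cdot p_S)\,F(\bj_{S^c},p_S)\,G(\bj_S,-p_S),\qquad p_S\triangleq\tp(\bj_S).
\end{equation}
Here $\bj_S$ is the subtuple indexed by $S$.

The cubic polynomial $G_3\triangleq\frac16\int\eta^3$ has coefficient $1$. We shall use the operators
$$
\cB F\triangleq\{F,G_3\}_b=dF[\eta\,\partial_b\eta],\qquad \cX_iF\triangleq dF[X_i]\quad(i=0,1),\qquad \cX\triangleq\cX_0+\cX_1.
$$
The operators $\cB$ and $\cX_1$ raise the degree by one, while $\cX_0F=\{F,H_2\}_\nu$ preserves it. From now on we identify $H$ with its Taylor series at the origin.

\begin{proposition}\label{prop-conj}
One has $H=e^{\cB}H_2$ and, for every formal series $F$,
\begin{equation}\label{conj}
e^{\cB}\cX F=\big\{e^{\cB}F,H\big\}_\nu.
\end{equation}
\end{proposition}

\begin{proof}
Let $F$ be a polynomial of degree $n$. By Lemma \ref{lem-contour}-(iii), we have $F(\Phi(r\eta))=r^nF(V(r))$ and $\frac{d}{dr}F(V)=(\cB F)(V)$. Iterating, we find that the Taylor series of $F\circ\Phi$ is $e^{\cB}F$. This applies in particular to $H_2$.

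By Lemma \ref{lem-contour}-(ii) and the chain rule, for $\eta$ smooth and $r$ small,
$$
(\cX F)\big(\Phi(r\eta)\big)=d(F\circ\Phi)(r\eta)\big[\partial_\nu\nabla H(r\eta)\big].
$$
The formulas \eqref{Phi} and \eqref{dPhi} show that $\Phi(r\eta)$, $d\Phi(r\eta)$ and $\nabla H(r\eta)$ depend smoothly on $r$ in the $C^\infty$ topology. Identifying the Taylor coefficients at $r=0$ gives \eqref{conj}. The case of a formal series follows degree by degree.
\end{proof}

\section{Linearization and structure of the frequencies}

\subsection{Balanced tuples}
The linearization of \eqref{X} at the origin is
$$
\partial_t\theta_j=\ii\,\Omega_j\theta_j,\qquad \Omega_j\triangleq(\nu\cdot j)\,\mm(j)=-\Omega_{-j}.
$$
We set $\Omega(\bj)\triangleq\Omega_{j_1}+\dots+\Omega_{j_n}$. For $s\geqslant0$, let $E_2(\theta)\triangleq\frac12\|\theta\|_s^2$. Formula \eqref{bracket} gives
\begin{equation}\label{diag}
\{F,H_2\}_\nu(\bj)=\ii\,\Omega(\bj)F(\bj),\qquad \{F,E_2\}_\nu(\bj)=\ii\sum_{i=1}^n(\nu\cdot j_i)|j_i|^{2s}\,F(\bj).
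\end{equation}

\begin{definition}
A tuple $\bj$ is \emph{balanced} if, for every integer $a\geqslant1$, the entries with $|j_i|^2=a$ add up to zero. Otherwise it is \emph{unbalanced}.
\end{definition}

A balanced tuple satisfies $\tp(\bj)=0$ and $\Omega(\bj)=0$. By \eqref{diag},
\begin{equation}\label{commute}
\{Z,E_2\}_\nu=0\quad\hbox{whenever the coefficient of $Z$ is supported on balanced tuples.}
\end{equation}
We shall need the remaining tuples to be non-resonant, in the following weak sense.

\begin{definition}
Let $N\geqslant3$ and $\tau\geqslant1$. The condition $({\rm NR})_{N,\tau}$ holds if
$$
|\Omega(\bj)|\geqslant\langle\bj\rangle^{-\tau}
$$
for every unbalanced tuple which has length at most $N-2$, or has length at most $N$ and $\tp(\bj)=0$.
\end{definition}

A non-empty $n$-tuple has $\langle\bj\rangle\geqslant n+1\geqslant2$. Multiplicative constants can thus be absorbed in the exponent $\tau$.

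\subsection{Non-degeneracy and transversality}
We call $(\alpha,\lambda)$ \emph{admissible} if there is $A\geqslant1$ such that
\begin{equation}\label{adm}
|\Omega(\bj)|\geqslant\langle\bj\rangle^{-An^2}\qquad\hbox{for all $n\geqslant1$ and all unbalanced $n$-tuples $\bj$.}
\end{equation}
In this case $({\rm NR})_{N,AN^2}$ holds for every $N$.

\begin{proposition}\label{prop-generic}
Let $b$ be Diophantine.
\begin{enumerate}
\item For each $\lambda\geqslant0$, the set of $\alpha\in(0,2)$ such that $(\alpha,\lambda)$ is not admissible has Hausdorff dimension zero.
\item For each $\alpha\in[0,2)$, the set of $\lambda>0$ such that $(\alpha,\lambda)$ is not admissible has Hausdorff dimension zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both cases together. The variable is $y=\frac\alpha2-1$ in case (i) and $y=\lambda^2$ in case (ii). It suffices to let $y$ range in a compact interval $I$. The constants below depend only on $I$, $b$ and the frozen parameter.

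Fix an unbalanced $n$-tuple $\bj$ and set $R=\langle\bj\rangle\geqslant n+1$. Grouping the entries of equal length, we write
$$
\phi(y)\triangleq\Omega(\bj)=\sum_{a\in\mathcal A}Y_a,\qquad Y_a\triangleq(\lambda^2+a)^{\frac\alpha2-1}\;\nu\cdot\!\!\sum_{|j_i|^2=a}j_i,
$$
where $\mathcal A$ is a set of at most $n$ integers in $[1,R^2]$. Since $\bj$ is unbalanced, \eqref{dioph} provides $a_0\in\mathcal A$ with $|Y_{a_0}|\geqslant R^{-C}$ on $I$.

\smallskip
$\blacktriangleright$ \emph{Transversality.} We have $\phi^{(q)}=\gamma_q\sum_aY_at_a^q$, where
$$
\gamma_q=1,\quad t_a=\log(\lambda^2+a)\quad\hbox{in case (i)},\qquad \gamma_q=\prod_{i=0}^{q-1}\big(\tfrac\alpha2-1-i\big),\quad t_a=\frac1{\lambda^2+a}\quad\hbox{in case (ii)}.
$$
In both cases $|t_a|\leqslant R^C$, $|t_a-t_{a'}|\geqslant R^{-C}$ for $a\neq a'$, and $R^{-C}\leqslant|\gamma_q|\leqslant R^n$ for $q\leqslant n$. Consider the Lagrange polynomial
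$$
\prod_{a\neq a_0}\frac{t-t_a}{t_{a_0}-t_a}=\sum_{q<n}\ell_qt^q,\qquad \sum_{q<n}|\ell_q|\leqslant R^{Cn}.
$$
It gives $Y_{a_0}=\sum_{q<n}\ell_q\gamma_q^{-1}\phi^{(q)}$. Consequently, for some constant $C_1$ and all $y\in I$,
\begin{equation}\label{transv}
\max_{q<n}|\phi^{(q)}(y)|\geqslant\beta\triangleq R^{-C_1n},\qquad \max_{q\leqslant n}|\phi^{(q)}(y)|\leqslant\beta^{-1}.
\end{equation}

$\blacktriangleright$ \emph{Sublevel sets.} Let $A\geqslant C_1+4$ and $\delta=R^{-An^2}$, so that $\delta<\beta/2$. Cut $I$ into at most $R^{Cn}$ intervals of length at most $\beta^2/2$. By \eqref{transv}, on each of them there is $q<n$ such that $|\phi^{(q)}|\geqslant\beta/2$ throughout.

If $q=0$, the interval does not meet $\{|\phi|<\delta\}$. If $q\geqslant1$, Rolle's theorem shows that $\{|\phi|<\delta\}$ has at most $2q+1$ components in it. On a component of length $\ell$, the mean value theorem for the finite difference of order $q$ gives $(\ell/q)^q\beta/2\leqslant2^q\delta$. Hence
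$$
\ell\leqslant2n(2\delta/\beta)^{1/n}\leqslant R^{-(A-C_1-3)n}.
$$
Thus $\{y\in I:|\phi|<\delta\}$ is covered by at most $R^{C_2n}$ intervals of this length.

\smallskip
$\blacktriangleright$ \emph{Conclusion.} Fix $\varrho>0$ and put $A'=\varrho(A-C_1-3)-C_2$. The set where \eqref{adm} fails for a given large $A$ is covered by intervals $I_k$ such that
$$
\sum_k|I_k|^\varrho\leqslant\sum_{n\geqslant1}\ \sum_{\bj\in(\Z^2_*)^n}\langle\bj\rangle^{-A'n}\leqslant\sum_{n\geqslant1}\Big(\sum_{j\in\Z^2_*}(1+|j|)^{-A'}\Big)^n.
$$
The right-hand side tends to zero as $A\to\infty$. A non-admissible parameter belongs to this set for every $A$. The non-admissible parameters therefore have zero $\varrho$-dimensional Hausdorff measure, for every $\varrho>0$.
\end{proof}

\subsection{The classical exponents}
Let $\lambda=0$. The tuple $(j,-2j)$ for $\alpha=1$ and the tuple $(2j,2j,-j)$ for $\alpha=0$ are unbalanced and have $\Omega(\bj)=0$. These two exponents are thus not admissible. The non-resonance condition still holds at low order.

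\begin{proposition}\label{prop-classical}
Let $\lambda=0$.
\begin{enumerate}
\item If $\alpha=0$ and $b$ is Diophantine, then $({\rm NR})_{4,\tau}$ holds for some $\tau$.
\item If $\alpha=1$, then for almost every $b$ the condition $({\rm NR})_{3,\tau}$ holds for some $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{(i)} Here $\Omega(\bj)=\nu\cdot W$ with $W=\sum j_i/|j_i|^2$. The vector $W\prod|j_i|^2$ lies in $\Z^2$. By \eqref{dioph}, it is enough to show that $W\neq0$ for the unbalanced tuples under consideration.

Identify $\Z^2$ with $\Z[\ii]$, so that $W=0$ means $\sum1/j_i=0$. This is impossible for $n=1$. For $n=2$ it forces $j_2=-j_1$, and the tuple is balanced. Suppose now that $\tp(\bj)=0$ and $W=0$. For $n=3$, the polynomial $\prod(t-j_i)$ has the form $t^3-c$. Then $j_1/j_2$ is a primitive cube root of unity, and no such root lies in $\mathbb Q(\ii)$. For $n=4$, the polynomial $\prod(t-j_i)$ is even. Its roots come in opposite pairs, and the tuple is balanced.

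\smallskip
\textbf{(ii)} Tuples of length one are handled by \eqref{dioph}, and pairs with zero sum are balanced. For a triple, $\Omega(\bj)=\nu\cdot W$ with $W=\sum j_i/|j_i|$. Let $\varphi$ be the angle between $j_1$ and $j_2$. We have $4\cos^2\varphi\neq1$, since otherwise $\tan\varphi$ would be a rational number with square $3$. Therefore
$$
|W|\geqslant\Big|\Big|\frac{j_1}{|j_1|}+\frac{j_2}{|j_2|}\Big|-1\Big|\geqslant\frac{|1+2\cos\varphi|}{3}\geqslant\frac{|1-4\cos^2\varphi|}{9}\geqslant\frac1{9|j_1|^2|j_2|^2}\cdot
$$
The set of $b$ with $|\nu\cdot W|\leqslant\langle\bj\rangle^{-5}|W|$ has measure $O(\langle\bj\rangle^{-5})$, which is summable over the triples with zero sum. The Borel-Cantelli lemma concludes the proof.
\end{proof}

\section{Functional tools}

Throughout this section and the next one we fix $N\geqslant3$, $\tau\geqslant1$ and $s\geqslant0$. We set
\begin{equation}\label{param}
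M\triangleq N+1,\qquad \kappa\triangleq\frac{2(\tau+1)}{2-\alpha},\qquad K\triangleq K_0\,2^{2s+12\kappa M},\qquad \Lambda(\bj)\triangleq K\langle\bj\rangle^\kappa,
\end{equation}
where $K_0\geqslant320$ is a large constant depending only on $\alpha$. Note that $\kappa\geqslant\tau+1\geqslant2$.

\subsection{Symbol class}
For $2\leqslant n\leqslant M$ and $R\geqslant K$, introduce the complex domains
$$
D_n(R)\triangleq\Big\{\xi\in\C^2:\ |\re\xi|>\big(1+\tfrac nM\big)R,\quad |\im\xi|<\tfrac18\big(2-\tfrac nM\big)|\re\xi|\Big\}.
$$
They decrease when $n$ or $R$ increases.

\begin{definition}\label{def-class}
Let $2\leqslant n\leqslant M$ and $d,w\geqslant0$. A polynomial $F$ of degree $n$ belongs to $\cS_n^d(w)$ if the following two properties hold.
\begin{enumerate}
\item[(a)] For every $\bj$ with $\tp(\bj)=0$, one has $|F(\bj)|\leqslant\langle\bj\rangle^d\Lambda(\bj)^w$.
\item[(b)] For every $(n-2)$-tuple $\bk$ there is a holomorphic function $f_\bk$ on $D_n(\Lambda(\bk))$ such that
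$$
|f_\bk(\xi)|\leqslant|\re\xi|^d\Lambda(\bk)^w
$$
and $F\big(\bk,j,-j-\tp(\bk)\big)=f_\bk(j)$ for all $j\in\Z^2\cap D_n(\Lambda(\bk))$.
\end{enumerate}
We call $d$ the order and $w$ the weight.
\end{definition}

These classes increase with $w$ and are stable under multiplication by real numbers of modulus at most one. Since $\Lambda\geqslant K$,
\begin{equation}\label{sumrule}
\hbox{a sum of at most $K$ elements of $\cS_n^d(w)$ belongs to $\cS_n^d(w+1)$.}
\end{equation}

On $D_2(K)$ we have $\re(\xi\cdot\xi)\geqslant\frac{15}{16}|\re\xi|^2\geqslant1$ and $|\xi\cdot\xi|\leqslant2|\re\xi|^2$. So $\mm(\xi)=(\lambda^2+\xi\cdot\xi)^{\frac\alpha2-1}$ and $(\xi\cdot\xi)^s$ are holomorphic there, and are bounded by $1$ and $2^s|\re\xi|^{2s}$ respectively. It follows that
\begin{equation}\label{examples}
H_2\in\cS_2^0(0),\qquad G_3\in\cS_3^0(0),\qquad E_2\in\cS_2^{2s}(1).
\end{equation}

\begin{lemma}\label{lem-shift}
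Let $2\leqslant n<r\leqslant M$, $R\geqslant K$ and $d\geqslant0$. Let $f$ be holomorphic on $D_n(R)$ with $|f(\zeta)|\leqslant B|\re\zeta|^d$. If $\xi\in D_r(R)$ and $p\in\RR^2$ satisfies $|p|\leqslant R/K$, then $\xi+p\in D_n(R)$ and
$$
|f(\xi+p)-f(\xi)|\leqslant40M\,2^dB\,|p|\,|\re\xi|^{d-1}.
$$
\end{lemma}

\begin{proof}
Let $\rho=|\re\xi|/(20M)$, so that $|p|<\rho$. If $|\zeta-\xi|\leqslant\rho$, then
$$
|\re\zeta|>\big(1+\tfrac rM\big)\big(1-\tfrac1{20M}\big)R\geqslant\big(1+\tfrac nM\big)R
$$
and
$$
|\im\zeta|<\tfrac18\big(2-\tfrac rM+\tfrac2{5M}\big)|\re\xi|\leqslant\tfrac18\big(2-\tfrac nM\big)\big(1-\tfrac1{20M}\big)|\re\xi|\leqslant\tfrac18\big(2-\tfrac nM\big)|\re\zeta|.
$$
The ball of center $\xi$ and radius $\rho$ thus lies in $D_n(R)$, and $|f|\leqslant2^dB|\re\xi|^d$ on it. The estimate follows from the Schwarz lemma on the complex line through $\xi$ with direction $p$.
\end{proof}

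\subsection{Tame estimates}
The next lemma shows that polynomials of order $2s$ are controlled by the $H^s$ norm with no loss. The lower index $\sigma$ does not depend on $s$.

\begin{lemma}\label{lem-tame}
Let $\sigma\triangleq21\kappa^2M+2$. If $3\leqslant n\leqslant M$ and $F\in\cS_n^{2s}(7M)$, then
$$
|F(\theta)|\leqslant\exp\big(C\kappa M(s+\kappa M)\big)\,\|\theta\|_\sigma^{n-2}\|\theta\|_s^2,
$$
where $C$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
Let $\tp(\bj)=0$ with $|j_1|\geqslant\dots\geqslant|j_n|$, and set $\bk=(j_3,\dots,j_n)$. We claim that
\begin{equation}\label{refined}
|F(\bj)|\leqslant\langle\bj\rangle^{2s}\Lambda(\bk)^{21\kappa M}.
\end{equation}
If $|j_1|>2\Lambda(\bk)$, this follows from property (b). Otherwise $\langle\bj\rangle\leqslant5\Lambda(\bk)$, so that
$$
\Lambda(\bj)\leqslant K5^\kappa\Lambda(\bk)^\kappa\leqslant\Lambda(\bk)^{3\kappa},
$$
and \eqref{refined} follows from property (a).

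Now $\langle\bj\rangle\leqslant2M|j_1|$, $|j_1|\leqslant M|j_2|$ and $\langle\bk\rangle\leqslant M|j_3|$. Therefore
$$
|F(\bj)|\leqslant(2M)^{3s}K^{21\kappa M}M^{\sigma-2}\,|j_1|^s|j_2|^s|j_3|^{\sigma-2}.
$$
By symmetry, $|F(\theta)|$ is bounded by the sum of $|F(\bj)\theta_{j_1}\cdots\theta_{j_n}|$ over ordered tuples. For fixed $\bk$, we apply the Cauchy-Schwarz inequality to the sum in $j_1$. We then sum over $\bk$, using $\sum|j|^{\sigma-2}|\theta_j|\leqslant3\|\theta\|_\sigma$. The size of the constant follows from \eqref{param}.
\end{proof}

\section{Egorov type theorem and normal form}

\subsection{Stability of the symbol class}
Formula \eqref{bracket} contains a factor $v\cdot p_S$ which may be as large as the largest frequency. We show that the corresponding terms cancel in pairs. As a consequence, the Lie series generated by a polynomial of order zero preserves the order.

\begin{theorem}\label{thm-egorov}
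Let $F\in\cS_n^d(w)$ and $G\in\cS_{n'}^{d'}(w')$. Assume that $r\triangleq n+n'-2\leqslant M$, $d+d'\leqslant2s$ and $w,w'\leqslant10M$. Then, for any unit vector $v$,
$$
\{F,G\}_v\in\cS_r^{d+d'}(w+w'+1).
$$
\end{theorem}

\begin{proof}
\textbf{(a)} In \eqref{bracket} we have $p_S=\tp(\bj_S)$ and $-p_S=\tp(\bj_{S^c})$. The two tuples $(\bj_{S^c},p_S)$ and $(\bj_S,-p_S)$ therefore have size at most $\langle\bj\rangle$. Each term is bounded by $\langle\bj\rangle^{1+d+d'}\Lambda(\bj)^{w+w'}$. There are at most $2^M$ terms, and $2^M\langle\bj\rangle\leqslant\Lambda(\bj)$.

\smallskip
\textbf{(b)} Fix an $(r-2)$-tuple $\bk$ and write $\Lambda=\Lambda(\bk)$. Let $\bj=(\bk,j,j')$, with $j\in\Z^2\cap D_r(\Lambda)$ and $j'=-j-\tp(\bk)$. We denote by $f$ and $g$ the symbols of $F$ and $G$. We sort the subsets $S$ in \eqref{bracket} according to which of the two large entries $j,j'$ they contain.

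\smallskip
$\blacktriangleright$ \emph{$S$ contains neither $j$ nor $j'$.} Then $p_S$ does not depend on $j$, and $|p_S|\leqslant\langle\bk\rangle$. The factor $G(\bk_S,-p_S)$ does not depend on $j$ either. Its argument has size at most $2\langle\bk\rangle$, so that
$$
|G(\bk_S,-p_S)|\leqslant\big(2\langle\bk\rangle\big)^{d'}\big(2^\kappa\Lambda\big)^{w'}.
$$
The other factor is $f_{\widetilde\bk}(j)$, where $\widetilde\bk$ is obtained from $\bk$ by replacing the entries in $S$ by their sum. Thus $\Lambda(\widetilde\bk)\leqslant\Lambda$. The term extends holomorphically to $D_r(\Lambda)$, where $2\langle\bk\rangle\leqslant|\re\xi|$. The extension is bounded by
\begin{equation}\label{type1}
2^{10\kappa M}\langle\bk\rangle\,|\re\xi|^{d+d'}\Lambda^{w+w'}.
\end{equation}

$\blacktriangleright$ \emph{$S$ contains both $j$ and $j'$.} This is the previous case with the roles of $(F,S^c)$ and $(G,S)$ exchanged. The bound \eqref{type1} holds again.

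\smallskip
$\blacktriangleright$ \emph{$S$ contains exactly one of them.} Split $\bk$ into a subtuple $\bk'$ of length $n'-2$ and its complement $\bk''$, of length $n-2$. Put
$$
p'=\tp(\bk'),\qquad p''=\tp(\bk''),\qquad f=f_{\bk''},\qquad g=g_{\bk'}.
$$
Two subsets correspond to this splitting. The one which selects $(\bk',j)$ has $p_S=j+p'$ and contributes
$$
\ii\,v\cdot(j+p')\,F(\bk'',j+p',j')\,G(\bk',j,-j-p')=\ii\,v\cdot(j+p')\,f(j+p')\,g(j).
$$
The one which selects $(\bk',j')$ has $p_S=-j-p''$ and contributes
$$
-\ii\,v\cdot(j+p'')\,F(\bk'',j,-j-p'')\,G(\bk',j+p'',j')=-\ii\,v\cdot(j+p'')\,f(j)\,g(j+p'').
$$
Set $\widetilde f(\xi)=(v\cdot\xi)f(\xi)$ and $\widetilde g(\xi)=(v\cdot\xi)g(\xi)$. Since $\widetilde fg=f\widetilde g$, the sum of the two contributions is the value at $\xi=j$ of
\begin{equation}\label{cancel}
\ii\big(\widetilde f(\xi+p')-\widetilde f(\xi)\big)g(\xi)-\ii f(\xi)\big(\widetilde g(\xi+p'')-\widetilde g(\xi)\big).
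\end{equation}

If $p'\neq0$, then $n'\geqslant3$ and so $n<r$. Likewise, $p''\neq0$ implies $n'<r$. Moreover $|p'|,|p''|\leqslant\Lambda/K$. Lemma \ref{lem-shift} therefore applies with $R=\Lambda$ to each non-trivial difference in \eqref{cancel}. It shows first that the shifted points lie in the domains of $f$ and $g$, which justifies the identities above. Next, we have $|\widetilde f|\leqslant2|\re\xi|^{d+1}\Lambda^w$ and $|\widetilde g|\leqslant2|\re\xi|^{d'+1}\Lambda^{w'}$. So \eqref{cancel} is holomorphic on $D_r(\Lambda)$ and bounded by
\begin{equation}\label{type2}
320M\,2^{2s}\langle\bk\rangle\,|\re\xi|^{d+d'}\Lambda^{w+w'}.
\end{equation}

We finally add at most $2^M$ functions satisfying \eqref{type1} or \eqref{type2}. By \eqref{param},
$$
320M\,2^{M+2s+10\kappa M}\langle\bk\rangle\leqslant\Lambda,
$$
and property (b) follows.
\end{proof}

\subsection{Homological equation}
This is the only place where the dispersion has to be sublinear, that is, where $\alpha<2$ is needed.

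\begin{lemma}\label{lem-hom}
Assume $({\rm NR})_{N,\tau}$. Let $3\leqslant n\leqslant N$ and $F\in\cS_n^0(w)$. There is $\chi\in\cS_n^0(w+1)$ such that the coefficient of $F+\{H_2,\chi\}_\nu$ is supported on balanced tuples.
\end{lemma}

\begin{proof}
Set $\chi(\bj)=F(\bj)/(\ii\Omega(\bj))$ if $\bj$ is unbalanced, and $\chi(\bj)=0$ otherwise. This defines a real polynomial. By \eqref{diag}, $F+\{H_2,\chi\}_\nu$ has the required support. Property (a) holds because $\langle\bj\rangle^\tau\leqslant\Lambda(\bj)$.

To prove (b), fix an $(n-2)$-tuple $\bk$ and put $p=\tp(\bk)$. If $\bk$ is balanced, then $p=0$ and $(\bk,j,-j)$ is balanced for every $j$. The symbol of $\chi$ is zero in this case.

Suppose that $\bk$ is unbalanced, and let $j\in\Z^2\cap D_n(\Lambda(\bk))$. Both $j$ and $j+p$ are longer than every entry of $\bk$. The tuple $(\bk,j,-j-p)$ is then unbalanced, and
$$
\chi(\bk,j,-j-p)=\frac{f_\bk(j)}{\ii\big(\Omega(\bk)+\Omega_j-\Omega_{j+p}\big)}\cdot
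$$
The function $\Omega_\zeta=(\nu\cdot\zeta)\mm(\zeta)$ is holomorphic in the cone $|\im\zeta|<\frac12|\re\zeta|$, where it is bounded by $C|\re\zeta|^{\alpha-1}$. For $\xi\in D_n(\Lambda(\bk))$, the Cauchy estimate on the ball of radius $|\re\xi|/10$ gives
$$
|\Omega_{\xi+p}-\Omega_\xi|\leqslant C|p|\,|\re\xi|^{\alpha-2}\leqslant CK_0^{\alpha-2}\langle\bk\rangle^{1-\kappa(2-\alpha)}\leqslant\tfrac12\langle\bk\rangle^{-\tau},
$$
if $K_0$ is large enough in terms of $\alpha$. On the other hand, $|\Omega(\bk)|\geqslant\langle\bk\rangle^{-\tau}$ by $({\rm NR})_{N,\tau}$. The inverse of $\Omega(\bk)+\Omega_\xi-\Omega_{\xi+p}$ is thus holomorphic on $D_n(\Lambda(\bk))$ and bounded by $2\langle\bk\rangle^\tau\leqslant\Lambda(\bk)$. This proves (b).
\end{proof}

\subsection{Construction of the modified energy}

\begin{proposition}\label{prop-energy}
Assume $({\rm NR})_{N,\tau}$ and let $\sigma=21\kappa^2M+2$. For every $s\geqslant0$ there is a finite sum of polynomials $\cE_s$ such that, for all smooth $\theta$ with $\|\theta\|_\sigma\leqslant1$,
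\begin{equation}\label{energy}
\big|\cE_s(\theta)-\tfrac12\|\theta\|_s^2\big|\leqslant C_s\|\theta\|_\sigma\|\theta\|_s^2,\qquad |(\cX\cE_s)(\theta)|\leqslant C_s\|\theta\|_\sigma^{N-1}\|\theta\|_s^2.
\end{equation}
Here $C_s=\exp\big(C\kappa M(s+\kappa M)\big)$, and $C$ depends only on $\alpha$.
\end{proposition}

\begin{proof}
Brackets without a subscript are taken with $v=\nu$. All the weights that occur below are at most $7M$.

\smallskip
\ding{202} \emph{Normal form of the Hamiltonian.} By Proposition \ref{prop-conj}, \eqref{examples} and Theorem \ref{thm-egorov}, the term of degree $n\leqslant M$ in $H$ satisfies
$$
H_n=\frac{\cB^{n-2}H_2}{(n-2)!}\in\cS_n^0(n-2).
$$
We look for $\chi=\chi_3+\dots+\chi_N$, with $\chi_n$ of degree $n$, and write $\ad F\triangleq\{F,\chi\}$. The term of degree $n$ in $e^{\ad}H$ is the sum of at most $2^n$ expressions
\begin{equation}\label{terms}
\frac1{q!}\big\{\cdots\{H_{n_0},\chi_{n_1}\},\cdots,\chi_{n_q}\big\},\qquad \sum_{i=0}^q(n_i-2)=n-2.
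\end{equation}
For $3\leqslant n\leqslant N$, one of these expressions is $\{H_2,\chi_n\}$. Let $R_n$ be the sum of the others, and let $R_M$ be the whole term of degree $M$. Then $R_n$ involves only the $\chi_{n'}$ with $n'<n$. We prove by induction that the $\chi_n$ can be chosen so that
\begin{equation}\label{induction}
R_n\in\cS_n^0\big(7(n-2)-5\big)\quad(3\leqslant n\leqslant M),\qquad \chi_n\in\cS_n^0\big(7(n-2)-4\big)\quad(3\leqslant n\leqslant N),
\end{equation}
and so that $Z_n\triangleq R_n+\{H_2,\chi_n\}$ is supported on balanced tuples for $3\leqslant n\leqslant N$.

Assume that this has been done in degrees smaller than $n$. By Theorem \ref{thm-egorov}, an expression \eqref{terms} which occurs in $R_n$ has order zero and weight
$$
(n_0-2)+\sum_{i=1}^q\big(7(n_i-2)-3\big)=7(n-2)-6(n_0-2)-3q.
$$
For such an expression $n_0\geqslant3$ or $q\geqslant2$, so the weight is at most $7(n-2)-6$. The bound on $R_n$ follows from \eqref{sumrule}. If $n\leqslant N$, Lemma \ref{lem-hom} then provides $\chi_n$. This closes the induction, and we have
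\begin{equation}\label{NF}
e^{\ad}H=H_2+Z_3+\dots+Z_N+R_M+(\hbox{terms of degree}>M).
\end{equation}

\smallskip
\ding{203} \emph{Conjugation of the Sobolev norm.} Define the formal series
$$
E\triangleq e^{-\cB}e^{-\ad}E_2=E_2+E_3+E_4+\cdots
$$
For $3\leqslant n\leqslant M$, the polynomial $E_n$ is a sum of at most $2^n$ iterated brackets of $E_2$ with $G_3$ and the $\chi_{n'}$, with coefficients of modulus at most one. By \eqref{examples}, \eqref{induction} and Theorem \ref{thm-egorov}, each of these brackets has order $2s$ and weight at most $1+7(n-2)$. Hence
\begin{equation}\label{En}
E_n\in\cS_n^{2s}(7n-12).
\end{equation}

By the Jacobi identity, $e^{\ad}$ is an automorphism of the bracket. Using \eqref{conj}, we get
$$
\cX E=e^{-\cB}\big\{e^{-\ad}E_2,H\big\}=e^{-\cB}e^{-\ad}\big\{E_2,e^{\ad}H\big\}.
$$
According to \eqref{commute}, $E_2$ commutes with $H_2,Z_3,\dots,Z_N$. In view of \eqref{NF}, the series $\cX E$ has no term of degree at most $N$, and its term of degree $M$ is $\{E_2,R_M\}$. This means that $\cX_0E_2=0$,
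$$
\cX_0E_n+\cX_1E_{n-1}=0\quad(3\leqslant n\leqslant N),\qquad\hbox{and}\qquad \cX_0E_M+\cX_1E_N=\{E_2,R_M\}.
$$

\smallskip
\ding{204} \emph{Truncation.} Set $\cE_s\triangleq E_2+\dots+E_N$. The preceding relations give the exact identity
$$
\cX\cE_s=\cX_1E_N=\{E_2,R_M\}-\{E_M,H_2\}.
$$
By Theorem \ref{thm-egorov}, \eqref{induction}, \eqref{En} and \eqref{sumrule}, the right-hand side belongs to $\cS_M^{2s}(7M)$. We obtain \eqref{energy} by applying Lemma \ref{lem-tame} to this polynomial and to $E_3,\dots,E_N$.
\end{proof}

\section{Proof of the main results}

\subsection{Stability under a finite non-resonance condition}

\begin{proposition}\label{prop-stab}
Assume $({\rm NR})_{N,\tau}$. Let $s\geqslant0$, let $\sigma$ and $C_s$ be as in Proposition $\ref{prop-energy}$, and put $C_*\triangleq\max(C_s,C_\sigma)$. If $\theta_0$ is smooth and
$$
0<\eps\triangleq\|\theta_0\|_\sigma\leqslant\frac1{100\,C_*},
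$$
then the solution of \eqref{eq} is smooth and satisfies \eqref{bound} for
$$
|t|\leqslant T\triangleq\frac{\eps^{1-N}}{2^{N+3}C_*}\cdot
$$
\end{proposition}

\begin{proof}
Let $\theta$ be the maximal smooth solution given by Lemma \ref{lem-local}. We consider positive times, the argument being the same for negative ones. Suppose that $\theta$ exists on $[0,t_1]$, with $t_1\leqslant T$, and that $\|\theta(t)\|_\sigma\leqslant2\eps$ on this interval.

Let $s'\in\{s,\sigma\}$. The first inequality in \eqref{energy} gives
$$
\tfrac{12}{25}\|\theta\|_{s'}^2\leqslant\cE_{s'}(\theta)\leqslant\tfrac{13}{25}\|\theta\|_{s'}^2.
$$
Since $\theta$ is smooth, $\frac{d}{dt}\cE_{s'}(\theta)=(\cX\cE_{s'})(\theta)$. The second inequality in \eqref{energy} then yields
$$
\Big|\frac{d}{dt}\cE_{s'}(\theta)\Big|\leqslant2^{N+1}C_*\eps^{N-1}\cE_{s'}(\theta)=\frac1{4T}\,\cE_{s'}(\theta).
$$
As $\frac{13}{12}e^{1/4}<2$, Gronwall's lemma implies
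\begin{equation}\label{closing}
\tfrac12\|\theta_0\|_{s'}^2\leqslant\|\theta(t)\|_{s'}^2\leqslant2\|\theta_0\|_{s'}^2\qquad\hbox{on }[0,t_1].
\end{equation}
For $s'=\sigma$, this improves the assumed bound to $\|\theta(t)\|_\sigma\leqslant\sqrt2\,\eps$. Because $\sigma\geqslant4$, a continuity argument and the continuation criterion of Lemma \ref{lem-local} allow us to take $t_1=T$. Then \eqref{closing} with $s'=s$ gives \eqref{bound}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem $\ref{thm1}$]
The exceptional sets are those of Proposition \ref{prop-generic}. Let $(\alpha,\lambda)$ be admissible, with constant $A$, and let $\theta_0\neq0$. We apply Proposition \ref{prop-stab} at the order $N+2$, with $\tau=A(N+2)^2$. Then $M=N+3$ and $\kappa\leqslant CN^2$. The corresponding index $\sigma_N\triangleq\sigma$ satisfies $N\leqslant\sigma_N\leqslant CN^5$.

If $\eps\leqslant(2^{N+7}C_*)^{-1}$, the smallness condition of Proposition \ref{prop-stab} holds and
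$$
T=\frac{\eps^{-N-1}}{2^{N+5}C_*}\geqslant\eps^{-N}.
$$
Finally, if $s\leqslant\sigma_N$, then $\log C_*\leqslant C\kappa M(\sigma_N+\kappa M)\leqslant CN^8$. This gives the stated value of $\eps_{N,s}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm2}$]
Take $N=\lfloor c_1|\log\eps|^{1/8}\rfloor$, where $c_1>0$ is so small that $\eps^{1/2}\leqslant\exp(-CN^8)$, with the constant $C$ of Theorem \ref{thm1}. For $\eps$ small we have $\sigma_N\geqslant N\geqslant\max(s,1)$. Moreover,
$$
\|\theta_0\|_{\sigma_N}\leqslant\eps\,\sup_{y>0}\,y^{\sigma_N}e^{-\rho y^g}\leqslant\eps\Big(\frac{\sigma_N}{\rho g}\Big)^{\sigma_N/g}\leqslant\eps\,e^{C'N^6}\leqslant\eps^{1/2}
$$
for $\eps$ small. Theorem \ref{thm1} gives \eqref{bound} up to the time $\eps^{-N/2}\geqslant\exp\big(\frac{c_1}4|\log\eps|^{9/8}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm3}$]
Combine Proposition \ref{prop-classical} with Proposition \ref{prop-stab}, taking $N=4$ in case (i) and $N=3$ in case (ii).
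\end{proof}

\appendix

\section{Local theory}
The following statement is classical, see \cite{CCCGW}. We recall the proof in our periodic setting.

\begin{lemma}\label{lem-local}
For every $\theta_0\in C^\infty(\T^2)$ with zero average, \eqref{eq} has a unique maximal smooth solution. It can be continued as long as $\|\theta(t)\|_4$ stays bounded.
\end{lemma}

\begin{proof}
The linear part $X_0$ preserves all the Sobolev norms. The function $j_1\wedge j_2=\det(j_1,j_2)$ is alternating on the triples with zero sum. Writing $\mm_i=\mm(j_i)$ and $w_i=|j_i|^{2s}$, we find after symmetrization that $\frac{d}{dt}\|\theta\|_s^2$ is a cubic form whose coefficient is a constant multiple of
$$
(j_1\wedge j_2)\big[(\mm_1-\mm_2)(w_3-w_2)-(\mm_3-\mm_2)(w_1-w_2)\big].
$$
Let $|j_1|\geqslant|j_2|\geqslant|j_3|$. Then $|j_1\wedge j_2|\leqslant|j_1||j_3|$, $0<\mm_i\leqslant1$, and
$$
|\mm_1-\mm_2|\leqslant C|j_3||j_1|^{-1},\qquad |w_1-w_2|\leqslant C(s)|j_3||j_1|^{2s-1}.
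$$
The coefficient is thus bounded by $C(s)|j_3|^2|j_1|^s|j_2|^s$, and
$$
\Big|\frac{d}{dt}\|\theta\|_s^2\Big|\leqslant C(s)\|\theta\|_4\|\theta\|_s^2.
$$
The same estimate holds for the Galerkin approximations. By compactness, we obtain a smooth solution on an interval whose length depends only on $\|\theta_0\|_4$. This also gives the continuation criterion.

Let $h$ be the difference of two solutions $\theta$ and $\theta'$. Only one term contributes to $\frac{d}{dt}\|h\|_0^2$. After symmetrization in the two factors $h$, it is a constant multiple of
$$
\sum_{j_1+j_2+j_3=0}(j_1\wedge j_3)(\mm_1-\mm_2)\,h_{j_1}h_{j_2}\theta_{j_3}.
$$
The coefficient is bounded by $C|j_3|^2$, whatever the ordering of the frequencies. Hence $|\frac{d}{dt}\|h\|_0^2|\leqslant C\|\theta\|_4\|h\|_0^2$, and uniqueness follows.
\end{proof}

\end{document}
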